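# Nearly Ramanujan random Cayley graphs with few generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(\log\log n)$ uniformly random elements of $\mathrm{Alt}(n)$ give an expander Cayley graph, and that $k\gg(\log\log n)^2$ random elements give a nearly Ramanujan one. For simple groups of Lie type of rank $r$, the corresponding bounds are $O(\log 2r)$ and $k\gg(\log 2r)^2$, independently of the field. We also show that $O(\log\log d)$ random elements expand in any irreducible representation of dimension $d$ of any compact group. This is optimal and answers a question of Lovett, Moore and Russell.

## 1. Introduction

Let $g_1,\dots,g_k$ be independent uniform elements of a finite group $\Gamma$, and put
$$Z_t=g_t+g_t^{-1},\qquad X_t=Z_1+\dots+Z_t .$$
We use the same symbols for the images of these elements in a unitary representation. Let $\lambda$ be the maximum of $\|X_k\|$ over the nontrivial irreducible representations. It is the largest nontrivial eigenvalue, in absolute value, of the $2k$-regular Cayley graph. The graph is *nearly Ramanujan* if $\lambda\le(2+o(1))\sqrt{2k-1}$. By the Alon–Boppana bound, this is optimal when $\log k=o(\log|\Gamma|)$.

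### Previous results

- Alon and Roichman [AR] proved that $k=C\log|\Gamma|$ random elements give an expander. For $\mathrm{Alt}(n)$ this is $Cn\log n$, which to my knowledge was the best known order. Bounded degree expansion is known for specially constructed generators [Ka], and for random permutations acting on tuples of length $n^c$ [Ca].
- Brailovskaya and van Handel [BvH] proved that random Cayley graphs of nonabelian finite simple groups are nearly Ramanujan when $k\gg(\log|\Gamma|)^4$.
- In simple groups of Lie type of bounded rank, two random elements give an expander [BG, BGGT]. See [BB, Sa] for recent extensions. These results do not give the order $\sqrt k$ and do not cover unbounded rank.
- For one irreducible representation, Lovett, Moore and Russell [LMR] showed that $\Omega(\log\log|\Gamma|)$ random elements may be needed for a spectral gap. They asked to close the gap with the Alon–Roichman bound.

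### New results

"With high probability" (w.h.p.) means with probability tending to one as $|\Gamma|\to\infty$, uniformly in $k\ge2$.

**Theorem 1.** There is an absolute constant $C$ such that, for each fixed $\varepsilon\in(0,\frac12]$, the following hold w.h.p.

(a) If $\Gamma=\mathrm{Alt}(n)$, then
$$\lambda\le(2+\varepsilon)\sqrt{2k}+C\log\log n .$$
The same holds for $\mathrm{Sym}(n)$ with the sign representation omitted.

(b) If $\Gamma$ is a finite simple group of Lie type of rank $r$, then
$$\lambda\le(2+\varepsilon)\sqrt{2k}+C\log(r/\varepsilon).$$

Thus the number of random generators needed for $\mathrm{Alt}(n)$ drops from $n\log n$ to $\log\log n$ for expansion, and from $(n\log n)^4$ to $(\log\log n)^2$ for the nearly Ramanujan property. In bounded rank, any $k\to\infty$ gives nearly Ramanujan graphs.

For fixed $k$, taking $\varepsilon=(2k)^{-1/2}$ in (b) gives
$$\lambda\le2\sqrt{2k-1}+C\log(kr).$$
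For $\mathrm{PSL}_2(p)$ this has the same form as Friedman's 1991 bound for random regular graphs [Fr].

**Theorem 2.** Let $\rho$ be a nontrivial irreducible unitary representation of dimension $d$ of a compact group, and let the $g_i$ be independent and Haar distributed. Then
$$\mathbf E\Big\|\sum_{i=1}^k\rho(g_i)\Big\|\le C\sqrt{k\log\log(16d)} .$$
Consequently, a nontrivial finite group with $\mathrm{cl}(\Gamma)$ conjugacy classes satisfies $\mathbf E\lambda\le C\sqrt{k\log \mathrm{cl}(\Gamma)}$.

The threshold $k\asymp\log\log d$ matches the examples of [LMR]. The second assertion replaces $|\Gamma|$ by $\mathrm{cl}(\Gamma)$ in the Alon–Roichman theorem.

We do not prove that a bounded number of random elements expand in unbounded rank. Nor do we obtain $2\sqrt{2k-1}+o(1)$ for fixed $k$.

### Method

If $P$ is a projection of relative rank $\delta$ in an irreducible representation, Schur's lemma shows that $PgP$ is negligible outside relative rank about $\delta^2$. We deduce that the proportion of eigenvalues above a threshold decays doubly exponentially as the threshold rises. The moving thresholds are in the spirit of the barrier method [BSS].

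For permutations we add a combinatorial recursion that is exponentially faster again. It uses the exposure of trajectories from [BS] and the standard IMS localization formula.

**Notation.** We write $\operatorname{tr}$ for the normalized trace, $\|A\|_2^2=\operatorname{tr}A^*A$, and $\mu(X,z)=\operatorname{tr}1(X>z)$. The constants $c,C>0$ are absolute unless they carry a subscript. Words need not be reduced, and *nontrivial* means nontrivial in the free group.

## 2. Adding one matrix at a time

**Lemma 3.** Let $X,Z,R$ be Hermitian matrices with $\|Z\|\le2$. Let $z\in\mathbb R$, $\Delta,u>0$ and $a\ge0$. Suppose that $\varphi(x)\ge1/\max(\Delta,z-2-x)$ on $\mathbb R$, and that
$$Z+Z\varphi(X)Z\le a+R.$$
Then, with $P=1(X>z-2-\Delta)$,
$$\mu(X+Z,z+a+u)\le\mu(X,z)+u^{-2}\|PRP\|_2^2 .$$

*Proof.* Write a vector as $v=v_1+v_2$ with $v_1=Pv$. Then
$$\langle v,(X+Z-z)v\rangle\le\langle v_1,(X-z+Z)v_1\rangle+2\operatorname{Re}\langle v_2,Zv_1\rangle-\langle v_2,(z-2-X)v_2\rangle .$$
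On $\ker P$ we have $z-2-X\ge\Delta$. Completing the square bounds the last two terms by $\langle Zv_1,\varphi(X)Zv_1\rangle$. Hence
$$X+Z-z\le(X-z)_++a+PRP.$$
The first summand has relative rank $\mu(X,z)$, and $\mu(PRP,u)\le u^{-2}\|PRP\|_2^2$. The min-max principle completes the proof. ∎

**Proposition 4.** Let $Z_1,\dots,Z_k$ be Hermitian $d\times d$ random matrices of norm at most $2$, adapted to a filtration $(\mathcal F_t)$, with partial sums $X_t$. Fix $0\le y_0\le\dots\le y_k$, $\alpha\in(0,1]$, and $\Delta,K,L,p>0$ with $e^{\alpha L/2}\ge k^3K$. Fix functions $\varphi_t(x)\ge1/\max(\Delta,y_t-x)$.

Suppose that for each $0\le t<k$ the following hold on an event $\mathcal G_t\in\mathcal F_t$.

1. $\mu(X_t,y_t)\le e^{-L}$.
2. $Z_{t+1}+Z_{t+1}\varphi_t(X_t)Z_{t+1}\le y_{t+1}-y_t+R_t$, where $R_t$ is Hermitian and $\mathcal F_{t+1}$-measurable.
3. For every $\delta\le e^{-L}$ and every $\mathcal F_t$-measurable projection $P$ with $\operatorname{tr}P\le\delta$,
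$$\mathbf P\big(\|PR_tP\|_2^2>K\delta^{1+\alpha}\mid\mathcal F_t\big)\le p.$$

If $J,s\ge1$ are integers and $(1+\alpha/2)^JL>\log d$, then
$$\mathbf P\Big(\text{all }\mathcal G_t\text{ hold and }\lambda_{\max}(X_k)>y_k+(\Delta+2)J+2s\Big)\le(kJp)^s .$$

*Proof.* Put $\delta_j=\exp(-(1+\alpha/2)^jL)$. We recursively declare some steps to *fail*. Let $f_t$ count the failures among the first $t$ steps, and put
$$z_j(t)=y_t+(\Delta+2)j+t/k+2f_t,\qquad P_j=1(X_t>z_j(t)).$$
Step $t+1$ fails if $\mathcal G_t$ holds and, for some $0\le j<J$,
$$\operatorname{tr}P_j\le\delta_j\quad\text{but}\quad\|P_jR_tP_j\|_2^2>K\delta_j^{1+\alpha}.$$
This has conditional probability at most $Jp$. Hence $\mathbf P(f_k\ge s)\le(kJp)^s$.

Suppose all $\mathcal G_t$ hold. We claim that
$$\mu(X_t,z_j(t))\le t\delta_j/k\qquad(1\le j\le J).$$
This is clear for $t=0$. At a failed step every threshold rises by at least $2\ge\|Z_{t+1}\|$, so the claim persists.

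At any other step, the induction hypothesis and condition 1 give $\operatorname{tr}P_{j-1}\le\delta_{j-1}$. Apply Lemma 3 with $z=z_j(t)$, $a=y_{t+1}-y_t$ and $u=1/k$. The left side of the claim increases by at most $k^2K\delta_{j-1}^{1+\alpha}\le\delta_j/k$. This proves the claim.

Since $\delta_J<1/d$, no eigenvalue of $X_k$ exceeds $z_J(k)$. ∎

### Proof of Theorem 2

Put $Y=\sum_i\rho(g_i)$ and $\ell=\log\log(16d)$. The cases $d=1$ and $k\le\ell$ are immediate.

By Schur orthogonality, the entries of $Y$ have covariance matrix $(k/d)I$. The "user-friendly" bound of [BvH, §2.3.2] therefore gives
$$\mathbf E\|Y\|\le2\sqrt k+C\big(\sqrt k\,d^{-1/4}(\log d)^{3/4}+k^{1/3}(\log d)^{2/3}+\log d\big).$$
This settles $k>(\log d)^5$, so assume $\ell\le k\le(\log d)^5$.

It suffices to bound the expected positive part of $\lambda_{\max}(X_k)$ when $Z_t=\zeta\rho(g_t)+\bar\zeta\rho(g_t)^*$, for each $\zeta\in\{\pm1,\pm i\}$.

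Since $\mathbf EZ_t=0$, the Golden–Thompson inequality gives $\mathbf E\operatorname{tr}e^{uX_t}\le e^{2u^2k}$. Take $y_0=\sqrt{112k\log2k}$ and $L=12\log2k$. By Markov's inequality, with probability at least $1-1/k$ we have $\mu(X_t,y_0)\le e^{-L}$ for all $t$.

Schur's lemma gives $\mathbf E\,\rho(g)P\rho(g)^*=(\operatorname{tr}P)I$, so
$$\mathbf E\|PZ_{t+1}P\|_2^2\le4(\operatorname{tr}P)^2$$
for any fixed projection $P$. Proposition 4 thus applies with
$$\Delta=\sqrt{k/\ell},\quad\varphi_t=1/\Delta,\quad y_t=y_0+4t/\Delta,\quad R_t=Z_{t+1},$$
and with $K=s=1$, $\alpha=\frac12$, $p=4(2k)^{-6}$ and $J\le C\ell$. It gives $\lambda_{\max}(X_k)\le C\sqrt{k\ell}$ except with probability $C/k$. As $\|X_k\|\le2k$, the first assertion follows.

Changing one generator changes $\|X_k\|$ by at most $4$. The bounded differences inequality and a union bound over representations give
$$\mathbf E\lambda\le C\sqrt{k\log\log(16|\Gamma|)}+C\sqrt{k\log\mathrm{cl}(\Gamma)}.$$
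Pyber's bound $\mathrm{cl}(\Gamma)\ge c\log|\Gamma|/(\log\log|\Gamma|)^8$ [Py] absorbs the first term. ∎

## 3. A criterion for the sharp constant

It suffices to prove Theorem 1 with $2+C\varepsilon$ in place of $2+\varepsilon$.

For the groups in question, the sum of $d_\tau^{-2}$ over irreducible representations $\tau$ of dimension $d_\tau>1$ tends to zero [LS1, LS2]. In particular these dimensions tend to infinity, and we may assume
$$\sum_{\text{all }\tau}d_\tau^{-2}\le3.\tag{1}$$

For a nontrivial irreducible representation of dimension $d$, [BvH, §3.2.3] gives
$$\|X_k\|\le2\sqrt{2k}\Big(1+C\big[(\log d)^{3/4}d^{-1/4}+u^{1/2}d^{-1/2}+u^{2/3}k^{-1/6}+uk^{-1/2}\big]\Big)$$
except with probability $4de^{-u}$. Taking $u=4\log d$ handles, simultaneously and w.h.p., all representations with $d>1$ and $k>(\log d)^5$. From now on we consider only representations with
$$k\le(\log d)^5.\tag{2}$$

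### 3.1 A polynomial majorant

Put $\theta=(1+\varepsilon)\sqrt{2k}$, $\eta=\varepsilon^2/4$, and $y_t=\theta+2t/\theta+2t/k$. Then
$$y_t\ge(1+\eta)\,2\sqrt{2t}\quad(t\le k),\qquad y_k\le(2+\varepsilon^2)\sqrt{2k}+2 .$$
Let $D$ be the least even integer with $(1+\eta)^D\ge k$, and define
$$\varphi_t(x)=\sum_{j<D}\frac{x^j}{y_t^{j+1}}+\Big(\frac x{y_t}\Big)^D=\frac{1-(x/y_t)^D}{y_t-x}+\Big(\frac x{y_t}\Big)^D .$$
Considering separately $x\le y_t-1$, $y_t-1<x<y_t$ and $x\ge y_t$ shows that $\varphi_t(x)\ge1/\max(1,y_t-x)$.

Write $g=g_{t+1}$. Call a word *fresh* if it is $g^{\pm1}$, or if it is nontrivial and has the form $g^{e'}wg^e$, where $e,e'\in\{\pm1\}$ and $w$ has length at most $D$ in $g_1,\dots,g_t$. Expanding in the free group gives
$$Z_{t+1}+Z_{t+1}\varphi_t(X_t)Z_{t+1}=a_t+R_t,\tag{3}$$
where $a_t$ is a scalar and $R_t$ is a nonnegative combination of fresh words. Both the number of fresh words and the sum of their coefficients are at most $H=10(2k)^D$.

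There are at most $\mathrm{Cat}_i(2t)^i$ trivial words of length $2i$ in $t$ letters. The Catalan generating function therefore gives
$$a_t\le2\sum_{i\ge0}\frac{\mathrm{Cat}_i(2t)^i}{(\theta+2t/\theta)^{2i+1}}+2(1+\eta)^{-D}\le\frac2\theta+\frac2k=y_{t+1}-y_t.\tag{4}$$

### 3.2 Fresh words move small subspaces

Let $d_0$ be the least dimension of a nontrivial irreducible representation of $\Gamma$. For $\mathrm{Sym}(n)$ this is $1$.

**Lemma 5.** Assume (1). Let $0<\gamma\le1$ and $\alpha=\gamma/10$. Let $h$ be a random element with $\|\mathbf E\tau(h)\|\le d_\tau^{-\gamma}$ for every irreducible $\tau$. If $P$ is a projection in an irreducible representation $\rho$ and $\operatorname{tr}P\le\delta\le1$, then
$$\mathbf P\big(\|P\rho(h)P\|_2^2>2\delta^{1+\alpha}\big)\le2\min(\delta,1/d_0)^\alpha .$$

*Proof.* The function
$$F(x)=\|P\rho(x)P\|_2^2=\operatorname{tr}\big(P\rho(x)P\rho(x)^*\big)$$
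is nonnegative and positive definite. Its mean is $(\operatorname{tr}P)^2$. Hence $F(x)=\sum_\tau\operatorname{Tr}(\tau(x)F_\tau)$ with $F_\tau\ge0$, and
$$\sum_\tau\operatorname{Tr}F_\tau=F(1)\le\delta,\qquad\operatorname{Tr}F_\tau=d_\tau\,\mathbf E_x\big[F(x)\overline{\chi_\tau(x)}\big]\le d_\tau^2\delta^2 .$$
Splitting the sum at $d_\tau=B:=\delta^{-1/5}$ and using (1), we get
$$\mathbf EF(h)\le3B^4\delta^2+B^{-\gamma}\delta\le4\delta^{1+2\alpha}.$$
Markov's inequality proves the lemma when $\delta\le1/d_0$.

Otherwise, consider the positive definite function $F_0=F-(\operatorname{tr}P)^2$. Its square is positive definite and is at most $\delta^2$ at the identity. By Plancherel, the mean of $F_0^2$ is at most $\delta^2/d_0$. Expanding $F_0^2$ as above gives $\mathbf EF_0(h)^2\le2\delta^2d_0^{-\gamma}$. Thus
$$\mathbf P\big(F_0(h)>\delta^{1+\alpha}\big)\le2d_0^{2\alpha-\gamma}\le2d_0^{-\alpha}.\qquad∎$$

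Call $x\in\Gamma$ *$\gamma$-generic* if $|\chi(x)|\le\chi(1)^{1-\gamma}$ for every irreducible character $\chi$.

**Proposition 6.** Assume (1) and (2), with $d=\dim\rho$ sufficiently large in terms of $\varepsilon,\gamma$. Let $z_*\ge0$ and $L\ge(\log d)^{1/100}$. Let $\mathcal E$ be the event that all nontrivial words of length at most $D$ are $\gamma$-generic and that, in $\rho$,
$$\mu(|X_t|,y_t+z_*)\le e^{-L}\qquad\text{for all }t\le k.\tag{5}$$
Then, for every integer $s\ge1$,
$$\mathbf P\Big(\mathcal E,\ \|X_k\|>y_k+z_*+C_\gamma\log\big(2+\tfrac{\log d}L\big)+2s\Big)\le e^{-c_\gamma s\max(L,\log d_0)} .$$

*Proof.* Let $\mathcal G_t$ be the part of $\mathcal E$ that involves only $g_1,\dots,g_t$. Condition on these elements. For nontrivial irreducible $\tau$,
$$\mathbf E\tau(g^e)=0,\qquad\mathbf E\tau(g^{-e}wg^e)=\frac{\chi_\tau(w)}{d_\tau}I,\qquad\mathbf E\tau(g^ewg^e)=\frac{\iota_\tau}{d_\tau}\tau(w)^{-1}.$$
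Here $\iota_\tau\in\{0,\pm1\}$ is the Frobenius–Schur indicator, and the last identity uses $g^ewg^e=(g^ew)^2w^{-1}$. So on $\mathcal G_t$, Lemma 5 applies to every fresh word.

By (3) and (4), Proposition 4 applies with thresholds $y_t+z_*$ and
$$\Delta=1,\qquad K=2H^2,\qquad p=2He^{-\alpha\max(L,\log d_0)},\qquad J\le C_\gamma\log\big(2+\tfrac{\log d}L\big).$$
Indeed, (2) gives $\log(kJH)=O_{\varepsilon,\gamma}((\log\log d)^2)=o(L)$. This verifies the condition on $L$ and gives the stated probability.

Replacing every $Z_t$ by $-Z_t$ changes only the signs of coefficients in $R_t$. The same bound therefore holds for $-X_k$. ∎

Here is a direct way to verify (5). Suppose that $\ell$ is even, that $(2k)^\ell\le d^\gamma$, and that all nontrivial words of length at most $\ell$ are $\gamma$-generic. Then $\operatorname{tr}X_t^\ell\le(2\sqrt{2t})^\ell+1$, so
$$\mu(|X_t|,y_t)\le2(1+\eta)^{-\ell}.\tag{6}$$

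## 4. Groups of Lie type

Let $q$ be the field size. For a classical group, let $n$ be the dimension of the natural module. For an exceptional group put $n=2$. Then $n\asymp r$ and $\log|\Gamma|\le Cn^2\log q$. By [LaS] and [FG],
$$d_0\ge q^{cn},\qquad\mathrm{cl}(\Gamma)\le q^{Cn}.\tag{7}$$
By (2), we may assume $k\le(\log|\Gamma|)^5$.

**Lemma 7.** There are absolute constants $\gamma,c>0$ such that w.h.p. every nontrivial word of length at most $\ell_*$ is $\gamma$-generic, where
$$\ell_*=\sqrt n\ \text{ if }\log q\le n^4,\qquad\ell_*=\frac{c\log q}{n^2\log2k}\ \text{ otherwise}.$$

*Proof.* Larsen and Tiep [LT, Theorem A] prove
$$|\chi(x)|\le\chi(1)^{1-c\log|x^\Gamma|/\log|\Gamma|}.$$
For classical groups they prove the equivalent bound with exponent $1-c\operatorname{supp}(x)/n$. Here $\operatorname{supp}(x)$ is the codimension of the largest eigenspace of a lift of $x$. For classical groups it therefore suffices to obtain support at least $n/2$.

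*Classical groups with $\log q\le n^4$.* Here $n\to\infty$. By [EJ, Theorem 4.2], a nontrivial word of length $\ell<n/80$ has support at most $n/2$ with probability at most $|\Gamma|^{-c/\ell}$. A union bound over the $\exp(O(\sqrt n\log n))$ words suffices.

*Classical groups with $\log q>n^4$.* Here $q\to\infty$. The group $\Gamma$ is a central quotient of a subgroup of index at most $2$ in $\mathbf G(\mathbb F_q)$, where $\mathbf G$ is $\mathrm{SL}_n$, $\mathrm{SU}_n$, $\mathrm{Sp}_n$, or a connected special orthogonal group. As an affine variety in matrix coordinates over $\mathbb F_q$, the group $\mathbf G$ has degree at most $C^{n^2}$. It has at least $\frac12q^{\dim\mathbf G}$ rational points.

A nontrivial word $w$ of length $\ell$ involves at most $\ell$ letters. The discriminant of its characteristic polynomial has degree at most $n^3\ell$. It is not identically zero, because word maps on $\mathbf G$ are dominant [Bo]. Bézout's theorem and the bound $|V(\mathbb F_q)|\le\deg(V)q^{\dim V}$ show that $w$ has a repeated eigenvalue with probability at most $C^{n^2\ell}/q$. A union bound again suffices.

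*Exceptional groups.* Every nonidentity element is generic, since its class has size at least $d_0\ge|\Gamma|^c$. We use the Schwartz–Zippel estimate [BGGT, Proposition 5.4]: in bounded rank, a polynomial of degree $m$ that is nonzero on the ambient algebraic group vanishes on a proportion $O(mq^{-1/3})$ of the finite matrix group covering $\Gamma$. By [Bo], a nontrivial word of length $\ell$ is not identically central. Applying the estimate one letter at a time gives $\mathbf P(w=1)\le C\ell^2q^{-1/3}$. A union bound finishes the proof. ∎

**Proof of Theorem 1(b).** On the event of Lemma 7, apply (6) with an even $\ell\asymp\ell_*$. The condition $(2k)^\ell\le d^\gamma$ can be met by (7). This gives (5), with $z_*=0$ and $L=c\varepsilon^2\ell_*$, in every nontrivial irreducible representation. For large $|\Gamma|$ we have
$$D\le\ell_*,\qquad L\ge(\log d)^{1/100},\qquad\frac{\log d}L\le\frac{Cn^6\log2k}{\varepsilon^2}.$$
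Apply Proposition 6 with $s$ a large absolute constant. By (7), the failure probabilities sum to $o(1)$ over all representations. Thus w.h.p.
$$\lambda\le(2+C\varepsilon)\sqrt{2k}+C\log(n/\varepsilon)+C\log\log2k .$$
The last term is at most $\varepsilon\sqrt{2k}+C\log(1/\varepsilon)$. ∎

## 5. Alternating and symmetric groups

Throughout this section $n$ is large, $k\le n^6$ by (2), and
$$\Lambda=\log n,\qquad\kappa_0=\Lambda^{-20},\qquad\ell_0=2\lfloor n^{0.3}/2\rfloor .$$
We use two known facts.

**(S1)** For $x\ge1$, there are at most $e^{C\sqrt x}$ irreducible representations of dimension at most $e^x$.

Indeed, a partition whose longest row or column has length $n-j$ has dimension at least $e^{cj}$ [LS1, §2]. There are at most $2e^{C\sqrt j}$ such partitions.

**(S2)** If $x$ has at most $f$ fixed points, where $1\le f\le n$, then
$$|\chi(x)|\le\chi(1)^{1-c\log(n/f)/\Lambda}.$$

For $\mathrm{Sym}(n)$ this is [MS, Theorem 1]. It passes to $\mathrm{Alt}(n)$ as follows. A split character has the same character ratios as its parent except on one cycle type. There its values have modulus at most $n^{\sqrt n}$, while its degree is at least $e^{cn}$.

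The main task is to verify (5) with $L=(\log d)/\Lambda^{O(1)}$.

### 5.1 Trajectories

Fix $t$, put $g=g_{t+1}$, and let $W$ be a word in $g_1,\dots,g_{t+1}$. Apply its letters successively to a point of $[n]$. Each occurrence of $g^{\pm1}$, called a *$g$-step*, traverses a directed edge $x\to gx$ forwards or backwards.

Keep a stack of traversals. A $g$-step *pops* the top traversal if it reverses that traversal. Otherwise it is *pushed* onto the stack.

Consider segments of the trajectory whose ends are the start, the end, or moments just before or after a $g$-step. A segment is *closed* if it begins and ends at the same point. Call the starting point *exceptional for $W$* if some closed segment contains an edge whose first and last traversals in that segment have the same direction. These two traversals may coincide.

**Lemma 8.** If $W$ fixes a point that is not exceptional, then the final stack of that point is empty.

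*Proof.* Successive traversals of an edge have opposite directions. Otherwise the segment from just before the first to just before the second would be closed and would use that edge once. It follows that each closed segment uses every edge an even number of times.

We show by induction that any segment using every edge an even number of times cancels completely. Its first traversal is reversed at the next use of that edge. The part strictly between these two traversals is closed, so it cancels by induction. The remaining part uses every edge an even number of times, so it also cancels. ∎

**Lemma 9.** The following hold w.h.p.

**(W1)** Every nontrivial word of length at most $\ell_0$ has at most $n^{0.99}$ fixed points.

**(W2)** For every $t$ and every $W$ with $m\le n^{0.2}$ $g$-steps and $|W|m^2\le n\Lambda^{-45}$, at most $\kappa_0n/2$ points are exceptional.

*Proof.* We work in $\mathrm{Sym}(n)$. Conditioning the letters of a word to be even multiplies probabilities by at most $2^{|W|}$, which does not affect the union bounds below.

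For a reduced word of length $\ell\ge1$, expose a trajectory step by step. Its first repeated point must be reached by a newly exposed edge. So the expected proportion of fixed points is at most $\ell^2/(n-\ell)$.

For (W2), condition on $g_1,\dots,g_t$ and choose the starting point uniformly. Fix a segment and two $g$-steps $s\le s'$ in it with the same exponent. The point $x$ at the beginning of the segment is uniform and independent of $g$. Expose the trajectory forwards from $x$ until just before $s$. Also expose it backwards from $x$, placed at the end of the segment, until just after $s'$.

If the segment is closed and $s,s'$ are the first and last uses of an edge, then this edge is still unexposed and must join two known points. That has probability at most $1/(n-m)$. Summing over all choices, the expected proportion of exceptional points is $O(m^4/n)=O(n^{-0.2})$.

If a letter occurs $m_i$ times, composing it with a transposition changes at most $2m_i$ trajectories. Azuma's inequality shows that either proportion exceeds its mean by $\beta$ with probability at most $\exp(-c\beta^2n/m^2)$, where $m=\ell$ for (W1).

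For (W1), this gives $\exp(-cn^{0.38})$, and there are $\exp(O(n^{0.3}\Lambda))$ words. For (W2), it gives $\exp(-c|W|\Lambda^5)$, and there are at most $k(2k)^{|W|}$ pairs $(t,W)$ of each length. Both sums tend to zero. ∎

From now on, fix generators satisfying (W1) and (W2). In §§5.2–5.4 we also assume $k\le\sqrt n$.

### 5.2 Clusters of tuples

Fix a scale $N$ with $\ell_0\le N\le n\Lambda^{-46}$, and put $\nu=\lceil N\Lambda^{42}\rceil$. The group acts coordinatewise on $[n]^\nu$. Let $\operatorname{agr}(x,x')$ be the proportion of coordinates on which two tuples agree. This is invariant under the action.

Call $\omega\in[n]^\nu$ *good* if every $x=u\omega$ with $|u|\le N$ has the following properties.

**(G1)** $\operatorname{agr}(x,wx)\le\kappa_0$ for every nontrivial word $w$ of length at most $\ell_0$.

**(G2)** For every $(t,W)$ as in (W2) with $|W|\le N$, at most $\kappa_0\nu$ coordinates of $x$ are exceptional.

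There are $\exp(O(N\Lambda))$ conditions. By Hoeffding's inequality, each fails for a uniform $\omega$ with probability at most $e^{-\kappa_0^2\nu/2}$. So all but a proportion $e^{-N\Lambda^2/4}$ of tuples are good.

Fix a good $\omega$. Let $T$ be the largest even integer not exceeding $N\Lambda^{-124}$, and put $\mathcal B=\{u\omega:|u|\le T\}$. Define
$$m_j=\lfloor(N/\ell_j)^{1/4}\rfloor,\qquad\ell_{j+1}=6m_j\ell_j,\qquad\kappa_j=60^j\kappa_0,\qquad\log M_j=\frac{\ell_j}{180^j\Lambda},$$
stopping at the first index $I$ with $N/\ell_I\le\Lambda^{100}$.

Since $N/\ell_{j+1}\le(N/\ell_j)^{3/4}$, we have
$$I\le4\log\Lambda,\qquad\kappa_I<1,\qquad\log M_I\ge N\Lambda^{-122}>\log|\mathcal B|.\tag{8}$$
For $j<I$ we also have
$$m_j\ge1/\kappa_0,\quad4m_j\le n^{0.2},\quad\ell_{j+1}m_j^2\le N,\quad M_{j+1}=M_j^{m_j/30},\quad\log M_j\ge n^{0.29}.\tag{9}$$

The *$t$-distance* between two tuples is the least length of a word in $g_1,\dots,g_t$ carrying one to the other. A *$(t,\ell,M,\kappa)$-cluster* is a set of at least $M$ tuples in which any two distinct members have $t$-distance at most $\ell$ and agreement at most $\kappa$. A set is *$(t,j)$-thin* if it contains no $(t,\ell_j,M_j,\kappa_j)$-cluster. By (8), $\mathcal B$ is $(t,I)$-thin for every $t$.

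**Lemma 10.** Let $j<I$, let $U\subseteq\mathcal B$ be $(t+1,j+1)$-thin, and let $h$ be a fresh word. There are sets $V_h^+,V_h^-\subseteq U$, neither containing a $(t,2\ell_j,\sqrt{M_j},\kappa_j)$-cluster, such that
$$x,hx\in U\quad\Longrightarrow\quad x\in V_h^+\ \text{ or }\ hx\in V_h^-.$$

*Proof.* In this proof, "cluster" refers to the parameters in the statement. Write $m=m_j$ and $\kappa=\kappa_j$.

*Step 1: deletion.* Start with $Y=\{x\in U:hx\in U\}$ and repeat the following operations for as long as possible.

- If $x\in Y$ lies in no cluster contained in $Y$, delete it and put $x$ in $V_h^+$.
- If $hx\in hY$ lies in no cluster contained in $hY$, delete $x$ and put $hx$ in $V_h^-$.

Neither $V_h^+$ nor $V_h^-$ contains a cluster, as one sees by considering the member that was inserted first. It remains to show that the final $Y$ is empty.

*Step 2: random walks.* Suppose it is not. For each point of $Y$ fix a cluster in $Y$ containing it, and do the same for $hY$. Start at a fixed point of $Y$ and perform $m$ rounds. In each round, jump to a uniformly random *other* member of the current point's cluster. Then apply $h$ in odd rounds and $h^{-1}$ in even rounds. The endpoint lies in $U$.

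We claim that the endpoints of two independent walks have agreement at most $60\kappa$, except with probability $M_j^{-m/12}$. Given this, a union bound produces $\lceil M_j^{m/30}\rceil$ endpoints with pairwise agreement at most $\kappa_{j+1}<1$. Their $(t+1)$-distances are at most $2m(2\ell_j+D+2)\le\ell_{j+1}$. This contradicts the thinness of $U$.

To prove the claim, condition on the first walk. Let $W$ be the word that retraces it backwards and then follows the second walk. Each jump is represented by a word of length at most $2\ell_j$ in $g_1,\dots,g_t$. By (9), condition (G2) applies to $W$. Run the stack process for $W$ in every coordinate, starting from the endpoint of the first walk.

*Step 3: counting pops.* Let $A_i$ and $B_i$ be the proportions of coordinates that pop at the first and at the last $g$-step of round $i$ of the second walk. They are equal if $h=g^{\pm1}$.

If the round applies $g^{e'}wg^e$, a coordinate can push and then pop only when $e'=-e$ and $w$ fixes its position. In that case $w$ is nontrivial, so (G1) gives
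$$B_i\le A_i+\kappa.$$

Now let $i\ge2$, and suppose that round $i$ jumps from $x$ to $x'$. A coordinate whose previous $g$-step was a push can pop only if $x$ and $x'$ agree there. Such coordinates contribute at most $\kappa$ to $A_i$.

The remaining coordinates form a set $S$ of density $B_{i-1}$. Each can pop only if $x'$ takes one particular value there, determined by its stack. Let $E(x')\subseteq S$ be the set of those that would pop. For distinct members $x',x''$ of the cluster, $E(x')\cap E(x'')$ has density at most $\kappa$. Hence at most one member $x'$ has $E(x')$ of density greater than $(B_{i-1}+\kappa)/2$.

Call round $i\ge2$ *regular* if no such member is chosen. Then
$$A_i\le B_{i-1}+\kappa\ \text{ always},\qquad A_i\le\tfrac12B_{i-1}+\tfrac32\kappa\ \text{ in regular rounds}.$$
It follows that $B_i\le B_{i-1}+3\kappa-\frac12B_{i-1}1_{\{i\text{ regular}\}}$. Summing, and using $\kappa m\ge1$, gives $\sum_{i\text{ regular}}B_{i-1}\le8\kappa m$. The average number of pops per coordinate in regular rounds is therefore at most
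$$\sum_{i\text{ regular}}(A_i+B_i)\le\sum_{i\text{ regular}}(B_{i-1}+4\kappa)\le12\kappa m.\tag{10}$$

*Step 4: conclusion.* Given the past, a round $i\ge2$ fails to be regular with probability at most $1/(\sqrt{M_j}-1)$. So, except with probability
$$2^m(\sqrt{M_j}-1)^{-m/5}\le M_j^{-m/12},$$
at most $m/4$ rounds are not regular, counting the first.

On this event, consider a coordinate whose final stack is empty. It pops in at least half of the $g$-steps of the second walk, and hence at least $m/4$ times in regular rounds. By (10), such coordinates have density at most $48\kappa$. By Lemma 8 and (G2), the two endpoints have agreement at most $48\kappa+\kappa_0\le60\kappa$. ∎

### 5.3 Thin sets have small spectral radius

In this subsection $X_t$ acts on $\ell^2([n]^\nu)$, where it has nonnegative entries. Put
$$b=\lceil n^{0.26}\rceil,\qquad z_j(t)=(1+2/b^2)^t(y_t+3j).$$

**Lemma 11.** If $j\le I$ and $U\subseteq\mathcal B$ is $(t,j)$-thin, then $\|1_UX_t1_U\|\le z_j(t)$.

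*Proof.* The case $t=0$ is trivial.

Let $j=0$. By (G1) and thinness, fewer than $M_0$ points of $U$ lie within $t$-distance $\ell_0/2$ of any given point of $U$. Also by (G1), two words of length $\ell_0/2$ that carry a point of $U$ to the same place are equal in the free group. By Kesten's bound, at most $(2\sqrt{2t})^{\ell_0/2}$ words of this length represent a given element. Bounding the row sums of $(1_UX_t1_U)^{\ell_0/2}$ gives
$$\|1_UX_t1_U\|\le2\sqrt{2t}\,M_0^{2/\ell_0}=2\sqrt{2t}\,e^{2/\Lambda}\le y_t .$$

We now deduce the case $(t+1,j+1)$ from the cases $(t,j+1)$ and $(t,j)$. Write $X=X_t$, $Z=Z_{t+1}$ and $z=z_{j+1}(t)$. The set $U$ is also $(t,j+1)$-thin, so $\|1_UX1_U\|\le z$.

Let $V$ be the union of the sets $V_h^\pm$ over all fresh $h$. No fresh word carries a point of $U\setminus V$ into $U\setminus V$. Let $\bar V$ consist of the points of $U$ within $t$-distance $b$ of $V$.

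The set $\bar V$ is $(t,j)$-thin. Indeed, it is covered by at most $2H(2k+1)^b\le\sqrt{M_j}$ translates $uV_h^\pm$, where $u$ has length at most $b$ in $g_1,\dots,g_t$. A $(t,\ell_j,M_j,\kappa_j)$-cluster would have at least $\sqrt{M_j}$ members in one translate. Applying $u^{-1}$ would give a cluster in $V_h^\pm$ of diameter at most $\ell_j+2b\le2\ell_j$, contrary to Lemma 10. Thus $X'=1_{\bar V}X1_{\bar V}$ has norm at most $z_j(t)\le z-3$.

Let $f\ge0$ be a unit vector supported on $U$. Put
$$\psi(x)=\tfrac\pi2\min\big(1,\operatorname{dist}_t(x,V)/b\big),\qquad f_1=f\sin\psi,\qquad f_2=f\cos\psi .$$
Then $f_1$ is supported on $U\setminus V$, $f_2$ is supported on $\bar V$, and $\|f_1\|^2+\|f_2\|^2=1$. Along each edge of $X$ we have $\cos(\psi(x)-\psi(x'))\ge1-2/b^2$. Hence
$$\langle f,Xf\rangle\le z\|f_1\|^2+\langle f_2,X'f_2\rangle+2z/b^2 .$$
Since $f\le f_1+f_2$ and $\langle f_1,Zf_1\rangle=0$, we also have
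$$\langle f,Zf\rangle\le2\langle f_2,Zf_1\rangle+2\|f_2\|^2 .$$
Adding these inequalities, and writing $v=1_{\bar V}Zf_1$, we obtain
$$\begin{aligned}\langle f,(X+Z)f\rangle-(1+2/b^2)z&\le2\langle f_2,v\rangle-\langle f_2,(z-2-X')f_2\rangle\\&\le\langle v,\varphi_t(X')v\rangle\\&\le\langle Zf_1,\varphi_t(X)Zf_1\rangle=a_t\|f_1\|^2 .\end{aligned}$$
The second line completes the square, as in Lemma 3. The third uses that all entries and all coefficients of $\varphi_t$ are nonnegative. The equality follows from (3), because $\langle f_1,hf_1\rangle=0$ for every fresh $h$.

By (4), $(1+2/b^2)z+a_t\le z_{j+1}(t+1)$. The Perron–Frobenius theorem completes the induction. ∎

### 5.4 Return to irreducible representations

**Lemma 12.** Suppose $k\le\sqrt n$ and $\log d>\ell_0\Lambda^{50}$. Then (W1) and (W2) imply (5) with
$$L=\Lambda^{-175}\log d,\qquad z_*=2\eta y_k+14\log\Lambda .$$

*Proof.* Take $N=\Lambda^{-50}\log d$. This is an admissible scale because $\log d\le n\Lambda$. Put $z=z_I(t)$. By (8) and $k/b^2\to0$,
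$$z\le(1+o(1))(y_t+12\log\Lambda).$$
For good $\omega$, Lemma 11 applied to $\mathcal B$ gives $\langle\delta_\omega,X_t^T\delta_\omega\rangle\le z^T$.

Let $\operatorname{fix}(w)$ be the proportion of points of $[n]$ fixed by $w$. Averaging over all $\omega$ gives
$$\sum_w\operatorname{fix}(w)^\nu\le z^T+(2k)^Te^{-N\Lambda^2/4}\le2z^T,$$
where the sum is over all words of length $T$ in $g_1,\dots,g_t$.

Put $\beta=\Lambda^{-168}$. Since $(1-\beta)^{-\nu}\le e^{T/\Lambda}$, at most $2z^Te^{T/\Lambda}$ of these words have $\operatorname{fix}(w)\ge1-\beta$. By (S2), every other word satisfies
$$|\operatorname{tr}\rho(w)|\le\exp(-c\Lambda^{-169}\log d)\le(2k)^{-T},$$
because $T\log2k\le\Lambda^{-173}\log d$.

Hence $\operatorname{tr}X_t^T\le3z^Te^{T/\Lambda}$ in $\rho$. Markov's inequality gives
$$\mu(|X_t|,(1+\eta)z)\le3e^{T/\Lambda}(1+\eta)^{-T}\le e^{-L}.$$
Finally, $(1+\eta)z\le y_t+z_*$ for large $n$. ∎

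**Proof of Theorem 1(a).** By (W1) and (S2), all nontrivial words of length at most $\ell_0$ are $\gamma$-generic for an absolute $\gamma>0$. Also $D\le\ell_0$. For each representation satisfying (2), we apply Proposition 6 in one of three ways.

1. *$\log d\le\ell_0\Lambda^{50}$.* Use (6) with the largest even $\ell\le\min(\ell_0,\gamma\log d/\log2k)$. This gives $z_*=0$ and $L=c\eta\ell$. Here $L\ge(\log d)^{0.9}$ and $(\log d)/L\le\Lambda^{52}$. Take $s=1$.

2. *$\log d>\ell_0\Lambda^{50}$ and $k\le\sqrt n$.* Use Lemma 12. Again $L\ge(\log d)^{0.9}$, and now $(\log d)/L=\Lambda^{175}$. Take $s=1$.

3. *$\log d>\ell_0\Lambda^{50}$ and $k>\sqrt n$.* Use (6) with $\ell=\ell_0$, so that $z_*=0$ and $L=c\eta\ell_0$. Take $s=\lceil n^{0.22}\rceil$. The additive error in Proposition 6 is $O(\Lambda+s)=o(\sqrt k)$.

In each case, (W1) and (W2) imply the event $\mathcal E$ of Proposition 6, and $sL\ge(\log d)^{0.51}$. So the probability that (W1) and (W2) hold but
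$$\|X_k\|>(2+C\varepsilon)\sqrt{2k}+C\log\log n$$
is at most $\exp(-c(\log d)^{0.51})$. By (S1), these probabilities sum to $o(1)$ over the representations of dimension greater than one, all of which have $d\ge n-1$. Lemma 9 completes the proof. ∎

## References

[AR] N. Alon, Y. Roichman, Random Cayley graphs and expanders, *Random Structures Algorithms* 5 (1994).

[BB] O. Becker, E. Breuillard, Uniform expansion in finite groups of Lie type, arXiv:2608.00755.

[BG] J. Bourgain, A. Gamburd, Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$, *Ann. of Math.* 167 (2008).

[BGGT] E. Breuillard, B. Green, R. Guralnick, T. Tao, Expansion in finite simple groups of Lie type, *J. Eur. Math. Soc.* 17 (2015).

[Bo] A. Borel, On free subgroups of semi-simple groups, *Enseign. Math.* 29 (1983).

[BS] A. Broder, E. Shamir, On the second eigenvalue of random regular graphs, *FOCS* (1987).

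[BSS] J. Batson, D. Spielman, N. Srivastava, Twice-Ramanujan sparsifiers, *SIAM J. Comput.* 41 (2012).

[BvH] T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, *Geom. Funct. Anal.* 34 (2024).

[Ca] E. Cassidy, Random permutations acting on $k$-tuples have near-optimal spectral gap for $k=\mathrm{poly}(n)$, arXiv preprint (2024).

[EJ] S. Eberhard, U. Jezernik, Babai's conjecture for high-rank classical groups with random generators, *Invent. Math.* 227 (2022).

[FG] J. Fulman, R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, *Trans. Amer. Math. Soc.* 364 (2012).

[Fr] J. Friedman, On the second eigenvalue and random walks in random $d$-regular graphs, *Combinatorica* 11 (1991).

[Ka] M. Kassabov, Symmetric groups and expander graphs, *Invent. Math.* 170 (2007).

[LaS] V. Landazuri, G. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, *J. Algebra* 32 (1974).

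[LMR] S. Lovett, C. Moore, A. Russell, Group representations that resist random sampling, *Random Structures Algorithms* 47 (2015).

[LS1] M. Liebeck, A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, *J. Algebra* 276 (2004).

[LS2] M. Liebeck, A. Shalev, Fuchsian groups, finite simple groups and representation varieties, *Invent. Math.* 159 (2005).

[LT] M. Larsen, P. H. Tiep, Uniform character bounds for finite classical groups, *Ann. of Math.* 200 (2024).

[MS] T. Müller, J.-C. Schlage-Puchta, Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks, *Adv. Math.* 213 (2007).

[Py] L. Pyber, Finite groups have many conjugacy classes, *J. London Math. Soc.* 46 (1992).

[Sa] L. Sabatini, Cayley graphs of quasirandom groups, arXiv:2606.03801.
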